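\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\co}{\colon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\bb}{\mathcal{B}}
\newcommand{\zz}{\mathcal{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\sk}{\mathcal{S}}
\newcommand{\kk}{\Bbbk}
\newcommand{\un}{\mathbf{1}}
\newcommand{\mt}{\mathsf{t}}
\newcommand{\ve}{\varepsilon}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\nc}{\mathrm{nc}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\vect}{\mathrm{vect}_\kk}
\newcommand{\lev}{\mathrm{ev}}
\newcommand{\rcoev}{\widetilde{\mathrm{coev}}}

\begin{document}

\title[Two approaches to non-semisimple TQFTs]{On two approaches to non-semisimple 3-dimensional TQFTs}
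\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the TQFTs $\sk_\cc$ and $V_{\zz(\cc)}$ are isomorphic for every spherical finite tensor category $\cc$ over an algebraically closed field. Here $\sk_\cc$ is the non-semisimple Turaev--Viro theory of Costantino, Geer, Patureau-Mirand and Virelizier, and $V_{\zz(\cc)}$ is the non-semisimple Reshetikhin--Turaev theory of De~Renzi, Gainutdinov, Geer, Patureau-Mirand and Runkel derived from the center of $\cc$. Nothing is assumed about semisimplicity, dimension or characteristic. The isomorphism extends to cobordisms containing $\zz(\cc)$-colored ribbon graphs, and in this form it is unique.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section*{Introduction}

A 3-dimensional topological quantum field theory (TQFT) can be built from a spherical fusion category by a state sum \cite{TV,BW}, or from a modular fusion category by surgery \cite{RT,Tu}. The Drinfeld center links these constructions. Turaev and Virelizier \cite{TVi} proved that, for a spherical fusion category $\cc$ of non-zero dimension over an algebraically closed field, the state sum TQFT $\vert\cdot\vert_\cc$ is isomorphic to the surgery TQFT $\tau_{\zz(\cc)}$. Another proof is due to Balsam and Kirillov \cite{KB,Ba}. The purpose of this paper is to remove both the semisimplicity and the condition on the dimension.

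The state sum theory was extended to all spherical finite tensor categories $\cc$ by Costantino, Geer, Patureau-Mirand and Virelizier \cite{CGPV}. Their TQFT $\sk_\cc$ assigns to a surface a space of $\cc$-colored graphs, as in the string-net description of the Turaev--Viro theory \cite{Ki,Bar}. It is \emph{non-compact}: it is defined on those cobordisms in which every component meets the incoming boundary. This restriction cannot be lifted unless $\cc$ is a fusion category of non-zero dimension.

The surgery theory was extended to all modular finite tensor categories $\bb$ by De~Renzi, Gainutdinov, Geer, Patureau-Mirand and Runkel \cite{DGGPR}, building on the work of Lyubashenko \cite{Ly,KL}. Their TQFT $V_\bb$ is defined on cobordisms containing $\bb$-colored ribbon graphs, subject to an admissibility condition. For empty graphs this condition is exactly non-compactness.

The center of a spherical finite tensor category is modular \cite{ENO,Sh2,Sh3}. So every such $\cc$ yields two non-compact TQFTs, and our main result is that
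\begin{equation}\label{eq-main}
\sk_\cc\simeq V_{\zz(\cc)}
\end{equation}
as symmetric monoidal functors. We also extend $\sk_\cc$, by explicit formulas, to surfaces with $\zz(\cc)$-colored marked points and to cobordisms with $\zz(\cc)$-colored ribbon graphs. The isomorphism \eqref{eq-main} holds on this larger category, where it is unique.

Two parts of \eqref{eq-main} were known beyond the setting of \cite{TVi}. In dimension two, M\"uller, Schweigert, Woike and Yang \cite{MSWY} identified the string-net modular functor of a pivotal finite tensor category with the Lyubashenko modular functor of its center. This compares the spaces of surfaces and the actions of mapping class groups. For closed 3-manifolds, the equality of the two numerical invariants was proved for Hopf algebras by Reina \cite{Re}, and recently in general by Bridges, Cui and Geer \cite{BCG}, who also treat graphs in closed manifolds. These results do not compare the linear maps assigned to general cobordisms, and as far as we know \eqref{eq-main} has remained open. Runkel and Wang \cite{RW} formulate the corresponding expectation for their open-closed theory. Our proof uses neither \cite{MSWY} nor \cite{BCG}, and it gives the equality for closed manifolds as a corollary.

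The argument of \cite{TVi} first computes the state sum on closed manifolds and then uses that the spaces of surfaces are spanned by vectors coming from manifolds with one base. The theory $\sk_\cc$ has no such vectors, so we proceed differently. We mark a surface with a point colored by a projective object of $\zz(\cc)$. Ribbon graphs in the cylinder over the surface then act on both theories, and they act irreducibly on $V_{\zz(\cc)}$. Each handlebody provides a non-zero intertwiner, which is bijective by a dimension count. The intertwiner turns out to be independent of the handlebody and to commute with all handle attachments. Finally, an exact sequence removes the marked point.

Several ingredients come from earlier work. The action of the center through half braidings and the dimension count through the coend of the center follow \cite{TVi,BV}. The use of the skein action to control a theory goes back to Roberts \cite{Ro}, and it appears for non-semisimple modular functors in \cite{BrW,MSWY}. Proving independence of an auxiliary projective edge by using two such edges at once is a standard device of admissible skein theory \cite{CGPV,BH}.

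Section~\ref{sec-cat} collects the algebraic background. Sections~\ref{sec-skein} and~\ref{sec-surgery} describe the two theories on marked surfaces. The main theorems, a key lemma on dimensions, and the corollaries are stated in Section~\ref{sec-main}. Section~\ref{sec-deduction} derives the theorems from the key lemma, which is proved in Section~\ref{sec-coend}.

We work over an algebraically closed field $\kk$ of arbitrary characteristic. Manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientation.

\section{Spherical categories and their centers}\label{sec-cat}

\subsection{Finite tensor categories}
We use the terminology of \cite{EGNO} and treat monoidal categories as strict. In a finite tensor category the tensor product is exact, and the projective objects form an ideal stable under duality. A \emph{projective generator} is a projective object $G$ such that every projective object is a retract of some $G^{\oplus n}$.

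For a bifunctor on such a category which is exact in both variables, the coend exists. It is the quotient of the value at $(G,G)$ by the dinaturality relations for a basis of $\End(G)$, see \cite[Section 5.1]{KL}. These coends therefore commute with exact functors. In particular, let $W$ be a tensor product in which each of the variables $A_1,A_1^*,\dots,A_n,A_n^*$ occurs once. Then for projective $X$,
\begin{equation}\label{eq-coend}
\int^{A_1,\dots,A_n}\Hom(X,W)\simeq \Hom\Bigl(X,\int^{A_1,\dots,A_n}W\Bigr).
\end{equation}

\subsection{Modified traces and chromatic maps}\label{sec-chrom}
A finite tensor category $\cc$ is \emph{spherical} if it is pivotal and unimodular and has a non-zero two-sided modified trace on its projective objects. Such a trace is a family of linear forms $\mt_X\co\End_\cc(X)\to\kk$, indexed by the projective objects $X$, which is cyclic and compatible with left and right partial traces. For fusion categories this is the usual notion of sphericity. We fix a spherical finite tensor category $\cc$, a trace $\mt$, and a projective generator $G$ of $\cc$.

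The trace is non-degenerate \cite{GKP}. Thus for projective $X$ there are bases $(x_i)$ of $\Hom_\cc(\un,X)$ and $(x^i)$ of $\Hom_\cc(X,\un)$ with $\mt_X(x_ix^j)=\delta_{i,j}$. Set
$$\Omega_X=\sum_i x^i\otimes_\kk x_i,\qquad \Lambda_X=\sum_i x_ix^i\in\End_\cc(X).$$
The tensor $\Omega_X$ is natural with respect to morphisms between projective objects. It is also compatible with duality and with cyclic rotation of the tensor factors of $X$, see \cite[Lemma 1.1]{CGPV}. Two coupons of a diagram which are jointly colored by $\Omega_X$ are called a \emph{dual pair}.

By \cite{CGPV}, every projective object $Q$ has a \emph{chromatic map} $c_Q\in\End_\cc(G\otimes Q)$. This means that for all objects $X$,
\begin{equation}\label{eq-chrom}
(\id_X\otimes\lev_G\otimes\id_Q)(\Lambda_{X\otimes G^*}\otimes c_Q)(\id_X\otimes\rcoev_G\otimes\id_Q)=\id_{X\otimes Q}.
\end{equation}
Graphically, \eqref{eq-chrom} says the following. A bundle of parallel strands running next to a $Q$-colored edge may be interrupted by a dual pair, provided that the gap is bridged by a $G$-colored arc passing through the coupon $c_Q$.

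\subsection{The center}\label{sec-center}
Set $\bb=\zz(\cc)$. Its objects are the objects $A$ of $\cc$ equipped with a half braiding $\sigma_X\co A\otimes X\to X\otimes A$. With the duality morphisms of $\cc$ and the braiding given by $\sigma$, the finite tensor category $\bb$ is ribbon \cite{Sh3}. Its braiding is non-degenerate \cite{ENO,Sh2}, so $\bb$ is modular. In particular, the coend $\LL=\int^{A\in\bb}A^*\otimes A$ is isomorphic to $\LL^*$.

The forgetful functor $U\co\bb\to\cc$ is exact and faithful. Since $\cc$ is unimodular, the left adjoint $\Ind$ of $U$ is also a right adjoint \cite{Sh1}. Hence $U$ and $\Ind$ preserve projective objects. We often omit $U$ from the notation.

In diagrams, a strand colored by an object of $\bb$ may pass over any other strand. The crossing stands for the half braiding of the upper strand or its inverse, with the conventions of \cite[Section 12.1]{TVi}. Such a strand can be moved over any coupon, and any strand can be moved under a coupon colored by a morphism of $\bb$.

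We fix a projective object $P$ of $\bb$ and an epimorphism $\ve\co P\to\un$ in $\bb$.

\section{The skein TQFT}\label{sec-skein}

\subsection{Marked surfaces and cobordisms}\label{sec-cob}
A \emph{marking} $Y$ of a surface $\Sigma$ is a finite set of points, each equipped with a non-zero tangent vector, a sign, and an object of $\bb$ called its color. The marking is \emph{projective} if every component of $\Sigma$ contains a point with projective color.

Consider the category whose objects are closed marked surfaces and whose morphisms are pairs $(M,T)$, up to diffeomorphism. Here $M$ is a 3-cobordism and $T\subset M$ is a $\bb$-colored ribbon graph ending at the marked points. We use three symmetric monoidal subcategories
$$\Cob^\nc\subset\Cob^\nc_\bb\subset\Cob^\ad_\bb .$$
In $\Cob^\ad_\bb$, every component of $M$ meets the incoming boundary or contains an edge with projective color. In $\Cob^\nc_\bb$, every component meets the incoming boundary. In $\Cob^\nc$, moreover, the markings and graphs are empty.

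An \emph{elementary cobordism} of index $k\in\{1,2,3\}$ from $(\Sigma,Y)$ to $(\Sigma',Y)$ is the cylinder $\Sigma\times[0,1]$, with the strands $Y\times[0,1]$ inside, to which a $k$-handle is attached away from $Y$. We write $\Sigma^0$ for the complement of the attaching region and regard it as a part of both $\Sigma$ and $\Sigma'$. Every morphism of $\Cob^\nc_\bb$ is a composition of elementary cobordisms, diffeomorphisms, and cylinders containing graphs. To see this, take a generic Morse function without interior local minima.

The \emph{skein category} $\Sk(\Sigma)$ has the markings of $\Sigma$ as objects. Its morphisms are linear combinations of $\bb$-colored ribbon graphs in $\Sigma\times[0,1]$, modulo isotopy and the linear relations given by evaluation in $\bb$ inside balls. If $\Sigma$ is connected, then any marking $Y$ is isomorphic in $\Sk(\Sigma)$ to a single positive point. The color of this point is the tensor product of the colors of $Y$, dualized according to the signs, and we denote this object by $Y$ as well.

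\subsection{Nets}
A \emph{net} on a closed marked surface $(\Sigma,Y)$ is a $\cc$-colored graph with coupons, embedded in $\Sigma$, whose free ends are exactly the points of $Y$. At a point of $Y$ with color $A$, the edge follows the tangent vector, is oriented according to the sign, and is colored by $U(A)$. A net is \emph{admissible} if every component of $\Sigma$ contains a projective edge, that is, an edge with projective color.

Let $\sk(\Sigma;Y)$ be the vector space spanned by the admissible nets modulo the following relations.
\begin{enumerate}
\item[(N1)] Isotopy fixed near $Y$.
\item[(N2)] The linear relations given by evaluation in $\cc$ inside a box disjoint from~$Y$. We require that the component containing the box has a projective edge not entirely contained in the box.
\item[(N3)] An edge may be pushed across a marked point. It then passes under the edge ending at that point.
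\end{enumerate}
The space $\sk(\Sigma)=\sk(\Sigma;\emptyset)$ is the admissible skein module of \cite{CGPV}. Diffeomorphisms act on these spaces in the evident way, and disjoint unions go to tensor products.

Let $T\subset\Sigma\times[0,1]$ be a $\bb$-colored ribbon graph from $Y$ to $Y'$, and let $\Gamma$ be an admissible net on $(\Sigma,Y)$. Draw a generic diagram of $T$ with blackboard framing on top of $\Gamma$, and join the two graphs at $Y$. Reading the crossings as in Section~\ref{sec-center}, we obtain an admissible net $T\cdot\Gamma$ on $(\Sigma,Y')$.

\begin{lem}\label{lem-action}
This construction makes $Y\mapsto\sk(\Sigma;Y)$ a linear functor on $\Sk(\Sigma)$.
\end{lem}

\begin{proof}
Isotopies of $T$ and $\Gamma$ change the diagram by isotopies and by the following moves: framed Reidemeister moves in $T$; moves of strands of $T$ over or under coupons of $T$; moves of $T$ over the edges and coupons of $\Gamma$; and moves of an edge under an upper end of $T$. The last move is (N3). The others follow from (N2), because $\bb$ is ribbon, half braidings are natural and multiplicative, and the coupons of $T$ are morphisms of $\bb$.

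A relation for $T$ can be moved into a small ball whose projection misses the rest of the diagram, and it then becomes a relation (N2). Similarly, the box of a relation (N2) for $\Gamma$ can be taken disjoint from the diagram of $T$. A relation (N3) for $\Gamma$ becomes an isotopy. In each case a piece of a projective edge of $\Gamma$ stays outside the box in use. Compatibility with composition is clear.
\end{proof}

\subsection{Tendrils}
Let $e$ be an edge of a net with projective color $X$. The epimorphism $\id_X\otimes\ve$ has a section $X\to X\otimes P$. Insert a section as a coupon on $e$, and lead the new $P$-colored strand along a generic path, passing over everything it meets. We call this strand a \emph{tendril}.

A tendril may end at a new marked point with color $P$, or it may be \emph{capped} by the coupon $\ve$. Since $\ve$ is a morphism of $\bb$, a capped tendril can be pulled back along its path and removed. So capped tendrils do not change the class of a net. They allow us to place a projective edge anywhere on the surface.

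Fix a point $p\notin Y$ with a tangent vector and sign $+$. Write $(Y,A)$ for the marking $Y$ together with the point $p$ colored by $A$. Morphisms of $\bb$ act at $p$ by Lemma~\ref{lem-action}, and $(Y,\un)\simeq Y$ in $\Sk(\Sigma)$.

\begin{lem}\label{lem-descent}
For connected $\Sigma$ and any marking $Y$, the following sequence is exact:
\begin{equation}\label{eq-descent}
\sk(\Sigma;Y,P\otimes P)\xrightarrow{\ \ve\otimes\id-\id\otimes\ve\ }\sk(\Sigma;Y,P)\xrightarrow{\ \ve\ }\sk(\Sigma;Y)\longrightarrow0 .
\end{equation}
\end{lem}

\begin{proof}
Let $E$ be the cokernel of the first map. The second map induces a map $\bar\ve\co E\to\sk(\Sigma;Y)$, and we construct its inverse.

Given an admissible net $\Gamma$ missing $p$, attach a tendril ending at $p$, and let $\psi(\Gamma)\in E$ be the class of the result. Suppose that two tendrils are given. Attach both, the second passing over the first, and merge their ends at $p$ into one end colored by $P\otimes P$. The maps $\ve\otimes\id$ and $\id\otimes\ve$ cap one tendril or the other, and the capped tendril can be removed. Hence $\psi(\Gamma)$ does not depend on the tendril.

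Moving an edge of $\Gamma$ across $p$ amounts to (N3) at $p$. Apart from such moves, every instance of (N1)--(N3) is a sequence of moves supported in small disks missing $p$. For each of them we can choose the tendril outside the disk. So $\psi$ is well defined on $\sk(\Sigma;Y)$, and clearly $\bar\ve\psi=\id$.

Finally, take a net $\Gamma'$ ending at $(Y,P)$. Attach a tendril and merge its end with the end of $\Gamma'$ at $p$. Capping the old end gives $\psi\bar\ve(\Gamma')$, and capping the new end gives $\Gamma'$. These are equal in $E$, so $\psi\bar\ve=\id$.
\end{proof}

\subsection{Handle operators}\label{sec-handles}
To an elementary cobordism $M$ we assign an operator $\sk(M)\co\sk(\Sigma;Y)\to\sk(\Sigma';Y)$. The formulas are those of \cite{CGPV}, where $Y=\emptyset$.

\emph{Index 3.} The handle caps an unmarked sphere. The part of the net on this sphere is cut open along a projective edge and evaluated with $\mt$.

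\emph{Index 2.} Let $\gamma$ be the attaching circle. Choose a net which is transverse to $\gamma$ and has a projective edge crossing $\gamma$. The product $X$ of the colors read along $\gamma$ is then projective. Cut the net along $\gamma$, and put the dual pair $\Omega_X$ in the two new disks.

\emph{Index 1.} Let $\beta\subset\Sigma'$ be the belt circle. Choose a net lying in $\Sigma^0$ and having an edge with projective color $Q$ next to $\beta$. Add the circle $\beta$, colored by $G$, and join it to this edge by the coupon $c_Q$.

\begin{lem}\label{lem-handles}
These operators are well defined. They commute with the action of ribbon graphs contained in $\Sigma^0\times[0,1]$. Operators of index $1$ and $2$ with disjoint attaching regions commute with each other.
\end{lem}

\begin{proof}
In index 3 the marked points lie on other components, and the claim is contained in \cite{CGPV}. In the other cases we check that the arguments of \cite{CGPV} are unaffected by marked points.

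Consider index 2. Nets of the required form exist, since we can add a capped tendril crossing $\gamma$. By the rotation and duality properties of $\Omega$, the result does not depend on how we read the colors along $\gamma$. By naturality of $\Omega$, it does not change when a coupon or an arc is moved across $\gamma$, as long as some projective edge crosses $\gamma$ before and after. In particular, adding a capped tendril to a net of the required form has no effect. Using two tendrils at once, we see that the result for an arbitrary admissible net is independent of the tendril. The relations (N1)--(N3) are now respected, since each local move can be made while a tendril crosses $\gamma$ elsewhere.

Consider index 1. Suppose that two projective edges, colored by $Q$ and $Q'$, lie next to $\beta$, on the same side or on opposite sides. Start from the net defined with $c_Q$, and apply \eqref{eq-chrom} to the $G$-colored circle near $Q'$. The circle now consists of an arc through $c_Q$ and an arc through $c_{Q'}$, joined by a dual pair. By the rotation and duality properties of $\Omega$, this description is symmetric in $Q$ and $Q'$. Move the two coupons of the pair along $\beta$ until they are near $Q$, and apply \eqref{eq-chrom} backwards. We get the net defined with $c_{Q'}$. So the result is independent of the projective edge and of the chromatic map. As above, it follows that the relations inside $\Sigma^0$ are respected.

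It remains to move an edge $e$ across a foot of the handle, that is, to slide $e$ over $\beta$. Let a segment of $e$ run parallel to $\beta$. Using tendrils, place a projective edge $Q'$ next to this segment, on the side facing away from $\beta$. Place another projective edge $Q$ next to $\beta$, on the same side as $e$ and away from the segment. Start from the net defined with $c_Q$, and apply \eqref{eq-chrom} near $Q'$ to the bundle formed by $e$ and the circle. Move the two coupons of the dual pair in opposite directions around $\beta$ until they are near $Q$; they drag the two halves of $e$ with them. Applying \eqref{eq-chrom} backwards joins these halves. We obtain the net defined with $c_{Q'}$, in which $e$ has been slid over $\beta$.

For the commutation statements, choose a net which already has the required projective edges. The operations in question then take place in disjoint parts of the surface.
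\end{proof}

\subsection{The functor $\sk_\cc$}
We use the following form of the main result of \cite{CGPV}.

\begin{thm}[{\cite[Theorem 3.3]{CGPV}}]\label{thm-cgpv}
On unmarked surfaces, the handle operators and the action of diffeomorphisms define a symmetric monoidal functor $\sk=\sk_\cc\co\Cob^\nc\to\vect$.
\end{thm}

The value of $\sk$ on the ball $D^3\co S^2\to\emptyset$ is non-zero, because $\mt\neq0$.

\section{The surgery TQFT}\label{sec-surgery}

\subsection{The functor $V_\bb$}
Fix a non-zero integral $\Lambda\co\un\to\LL$, and let $\mt^\bb$ be the modified trace of $\bb$, normalized in terms of $\Lambda$ as in \cite{DGGPR}. Let $F_\Lambda$ be Lyubashenko's evaluation of $\bb$-colored ribbon graphs together with framed links colored by $\Lambda$. Its values $\Delta_\pm$ on the unknots with framing $\pm1$ are non-zero. Choose $\DD\in\kk$ with $\DD^2=\Delta_+\Delta_-$, and set $\delta=\Delta_+/\DD$.

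The TQFT $V=V_\bb$ has the following properties, see \cite[Sections 3 and 4]{DGGPR} and also \cite{HR}.
\begin{enumerate}
\item[(V1)] $V$ is a symmetric monoidal functor to $\vect$ from the extension of $\Cob^\ad_\bb$ in which a surface carries a Lagrangian $\lambda\subset H_1(\Sigma;\mathbb R)$ and a cobordism carries an integer weight. Raising the weight by $1$ multiplies $V$ by $\delta$. The weight of a composition $M'\circ M$ along $(\Sigma,\lambda)$ is the sum of the weights minus the Maslov index $\mu(\lambda_-,\lambda,\lambda_+)$. Here $\lambda_-$ and $\lambda_+$ are the Lagrangians of $\Sigma$ induced by $M$ and $M'$.
\item[(V2)] Let $M$ be closed, of weight $0$, and obtained from $S^3$ by surgery on a link $L$ with $\ell$ components and signature $s$. Then
$$V(M,T)=\DD^{-1-\ell}\,\delta^{-s}\,\mt^\bb_Q(f),$$
where $f\in\End_\bb(Q)$ is the value of $F_\Lambda$ on $L\cup T$ cut open along an edge with projective color $Q$. On morphisms of $\Cob^\nc_\bb$, the functor $V$ respects the relations given by evaluation in $\bb$ inside balls.
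\item[(V3)] Let $N$ be any connected cobordism from $\emptyset$ to a surface $\Sigma$, which may be disconnected. Then $V(\Sigma;Y)$ is spanned by the vectors $V(N,T)$, where $T$ runs over the ribbon graphs in $N$ which end at $Y$ and have a projective edge.
\item[(V4)] If $\Sigma$ is connected of genus $g$, then, naturally in the colors of $Y$,
$$V(\Sigma;Y)^*\simeq\Hom_\bb(\LL^{\otimes g}\otimes Y,\un).$$
\end{enumerate}
In \cite{DGGPR}, property (V3) is stated for graphs which may also have components colored by $\Lambda$. It is shown there that, in the presence of a projective edge, these components can be replaced by ordinary ones.

Since $\LL\simeq\LL^*$, property (V4) gives
\begin{equation}\label{eq-dimV}
\dim V(\Sigma;Y)=\dim\Hom_\bb(Y,\LL^{\otimes g}).
\end{equation}
Cylinders with the same Lagrangian on both bases cause no Maslov corrections. So $Y\mapsto V(\Sigma;Y)$ is a linear functor on $\Sk(\Sigma)$.

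We call $\bb$ \emph{anomaly free} if $\Delta_+=\Delta_-$. In that case we take $\DD=\Delta_\pm$. Then $\delta=1$, the weights and Lagrangians play no role, and $V$ is a functor on $\Cob^\ad_\bb$.

\subsection{Projective markings}
A \emph{handlebody for} a connected surface $\Sigma$ is a weighted cobordism $H\co\Sigma\to\emptyset$ whose underlying manifold is a handlebody. Let $\Sk(H;Y)$ be the vector space spanned by the $\bb$-colored ribbon graphs in $H$ ending at $Y$, modulo isotopy and evaluation in balls.

\begin{lem}\label{lem-V}
Let $\Sigma$ be connected.
\begin{enumerate}
\item[(a)] For projective markings $Y$ and $Y'$, every linear map $V(\Sigma;Y)\to V(\Sigma;Y')$ is induced by a morphism of $\Sk(\Sigma)$.
\item[(b)] For a projective marking $Y$ and a handlebody $H$ for $\Sigma$, the map $T\mapsto V(H,T)$ is an isomorphism $\Sk(H;Y)\to V(\Sigma;Y)^*$.
\item[(c)] For any marking $Y$, the sequence \eqref{eq-descent} with $V$ in place of $\sk$ is exact.
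\end{enumerate}
\end{lem}

\begin{proof}
If $Y$ is projective, then the cylinder with the strands $Y\times[0,1]$ is admissible however its boundary is divided into source and target. Hence $(\Sigma,Y)$ is dualizable, and $V(\Sigma;Y)^*$ is the space of the oppositely oriented marked surface. Claim (a) is now (V3) for the connected manifold $\Sigma\times[0,1]$ with its whole boundary outgoing. The surjectivity in (b) is (V3) for $H$. In both cases, Maslov corrections only contribute non-zero scalars.

For the injectivity in (b), view $H$ as a ball with $g$ handles. Any graph is equivalent to one with a single coupon in the ball and a single strand, colored by some $A_i$, in the $i$-th handle. The color of the coupon lies in
$$\Hom_\bb(Y,A_1^*\otimes A_1\otimes\cdots\otimes A_g^*\otimes A_g).$$
Moving a morphism along a handle gives the dinaturality relation in $A_i$. By \eqref{eq-coend}, the space $\Sk(H;Y)$ is therefore a quotient of $\Hom_\bb(Y,\LL^{\otimes g})$. Now (b) follows from \eqref{eq-dimV}.

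For (c), observe that $\ve\otimes\id-\id\otimes\ve$ takes values in $\ker\ve$, and that it maps $P\otimes\ker\ve$ onto $\ker\ve$. So $P\otimes P\to P\to\un\to0$ is exact in $\bb$. By (V4), the functor $A\mapsto V(\Sigma;Y,A)$ is right exact.
\end{proof}

\section{Main theorems and applications}\label{sec-main}

\subsection{Main theorems}

\begin{thm}\label{thm-main}
Let $\cc$ be a spherical finite tensor category over an algebraically closed field. Then $\zz(\cc)$ is anomaly free, and the TQFTs $\sk_\cc$ and $V_{\zz(\cc)}$ are isomorphic as symmetric monoidal functors $\Cob^\nc\to\vect$.
\end{thm}

This is the unmarked part of a statement about ribbon graphs. For a projective object $Q$ of $\bb$, let $b_Q$ be the ball containing an unknotted $Q$-colored arc, viewed as a cobordism from $\emptyset$ to a sphere with two marked points. For $f\in\End_\bb(Q)$, let $T_f$ be the arc with coupon $f$ in the complementary ball of $S^3$ which closes this arc to an unknot with framing $0$.

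\begin{thm}\label{thm-graphs}
Let $\cc$ be as in Theorem~\ref{thm-main}, and let $\bb=\zz(\cc)$.
\begin{enumerate}
\item[(a)] Decompose a morphism of $\Cob^\nc_\bb$ as in Section~\ref{sec-cob}, and compose the operators of Section~\ref{sec-skein} assigned to the pieces. The result does not depend on the decomposition. This defines a symmetric monoidal functor $\sk_\cc\co\Cob^\nc_\bb\to\vect$.
\item[(b)] There is exactly one monoidal natural isomorphism $\Phi\co\sk_\cc\to V_\bb$ of functors on $\Cob^\nc_\bb$.
\item[(c)] For each projective $Q$ there is a unique vector $v_Q$ such that
$$\sk_\cc(D^3,T_f)(v_Q)=\DD^{-1}\,\mt^\bb_Q(f)\quad\text{for all } f\in\End_\bb(Q).$$
The rule $b_Q\mapsto v_Q$ extends $\sk_\cc$ to $\Cob^\ad_\bb$, and $\Phi$ remains natural.
\end{enumerate}
\end{thm}

The proofs rest on the following estimate, which takes the place of \cite[Lemma 11.3]{TVi}. It is close to the computation of string-net spaces in \cite{MSWY}, but only an inequality is needed, and this has a short direct proof.

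\begin{lem}\label{lem-key}
Let $X$ be a projective object of $\cc$ with $X\simeq X^*$. Let $\Sigma$ be a connected surface marked by one positive point with color $\Ind(X)$. Then
$$\dim\sk(\Sigma;\Ind(X))\leq\dim V(\Sigma;\Ind(X)).$$
\end{lem}

We deduce the theorems from Lemma~\ref{lem-key} in Section~\ref{sec-deduction}, and prove the lemma in Section~\ref{sec-coend}.

\subsection{Corollaries}
We first recover the main theorem of \cite{TVi}.

\begin{cor}
If $\cc$ is a spherical fusion category with $\dim\cc\neq0$, then the TQFTs $\vert\cdot\vert_\cc$ and $\tau_{\zz(\cc)}$ are isomorphic on the category of all cobordisms.
\end{cor}

\begin{proof}
These TQFTs restrict on $\Cob^\nc$ to $\sk_\cc$ and $V_{\zz(\cc)}$, see \cite{CGPV,DGGPR}. It remains to check that the isomorphism of Theorem~\ref{thm-main} respects the ball $b\co\emptyset\to S^2$. The cylinder $e\co S^2\sqcup S^2\to\emptyset$ gives a non-degenerate pairing in any TQFT, and $e\circ(b\sqcup\id)=D^3$. So the value on $b$ is determined by the values on $e$ and $D^3$, which lie in $\Cob^\nc$.
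\end{proof}

For a closed connected 3-manifold $M$, let $\dot M\co S^2\to\emptyset$ be $M$ with an open ball removed.

\begin{cor}\label{cor-closed}
Let $M$ be obtained from $S^3$ by surgery on a link $L$ with $\ell$ components, and let $T\subset\dot M$ be any closed $\zz(\cc)$-colored ribbon graph. Then
$$\sk_\cc(\dot M,T)=\DD^{-\ell}\,F_\Lambda(L\cup T)\;\sk_\cc(D^3).$$
\end{cor}

\begin{proof}
By (V3), the space $V(S^2)$ is spanned by balls containing a graph with a projective edge. Evaluating on these vectors with (V2) gives the same formula for $V$. Now apply Theorem~\ref{thm-graphs}.
\end{proof}

For $T=\emptyset$, Corollary~\ref{cor-closed} identifies the invariant of \cite{CGPT} with the Lyubashenko invariant of the center. This is the theorem of Bridges, Cui and Geer \cite{BCG}.

The next corollary is immediate from Theorem~\ref{thm-main}.

\begin{cor}
Up to isomorphism, the TQFT $\sk_\cc$ depends only on the ribbon category $\zz(\cc)$.
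\end{cor}

For example, if $\cc$ is modular with mirror $\overline\cc$, then $\sk_\cc\simeq V_{\cc\boxtimes\overline\cc}$. If $\cc$ is the category of modules over a finite-dimensional unimodular unibalanced Hopf algebra, then $\sk_\cc$ is the surgery TQFT of its Drinfeld double. Theorem~\ref{thm-main} also covers spherical fusion categories of dimension zero, such as the category of vector spaces graded by a finite group whose order is divisible by the characteristic of $\kk$.

\subsection{Remarks}
1. The gluing of two marked points with dual colors is effected by a 1-handle whose core is a colored arc. This is a morphism of $\Cob^\nc_\bb$, so $\Phi$ also respects the gluing maps of the underlying modular functors.

2. Sphericity is the natural limit of \eqref{eq-main}. For a pivotal finite tensor category $\cc$, the pivotal structure inherited by $\zz(\cc)$ is ribbon exactly when $\cc$ is spherical \cite{Sh3,MW}. For general finite tensor categories one expects a comparison of framed theories. We prove nothing about that case, nor about theories extended down to points.

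3. Runkel and Wang \cite{RW} expect their open-closed theory to agree both with $\sk_\cc$ and with $V_{\zz(\cc)}$. Theorem~\ref{thm-main} shows that on $\Cob^\nc$ these two expectations are equivalent, but it does not settle them.

\section{Deduction of Theorems~\ref*{thm-main} and~\ref*{thm-graphs} from Lemma~\ref*{lem-key}}\label{sec-deduction}

Until the end of Section~\ref{sec-anomaly}, surfaces carry Lagrangians and cobordisms carry weights. These are ignored by $\sk$.

\subsection{The map associated with a handlebody}
Let $\Sigma$ be connected, let $Y$ be a projective marking, and let $H$ be a handlebody for $\Sigma$. Choose a spine of $H$, that is, a graph whose complement is a collar $\Sigma\times[0,1)$. A generic ribbon graph $T\subset H$ ending at $Y$ misses the spine. It then defines a morphism $Y\to\emptyset$ of $\Sk(\Sigma)$. For $s\in\sk(\Sigma;Y)$ we obtain a vector $T\cdot s\in\sk(\Sigma)$, to which the linear form $\sk(H)$ of Theorem~\ref{thm-cgpv} applies.

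\begin{lem}\label{lem-slide}
The scalar $\sk(H)(T\cdot s)$ depends only on $s$ and the class of $T$ in $\Sk(H;Y)$.
\end{lem}

\begin{proof}
The ball of a relation can be moved off the spine. So, by Lemma~\ref{lem-action}, we only have to consider an isotopy in which an edge of $T$ crosses an edge of the spine. In the collar, this replaces $T$ by a graph $T'$ in which the edge is band-summed with a curve $\gamma'$. The curve $\gamma'$ bounds a disk in $H$ and lies above the rest of the diagram. After a preliminary isotopy of $T$, we may assume that the band is short.

Let $\gamma\subset\Sigma$ be a parallel copy of $\gamma'$ on the side opposite to the band. Represent $s$ by a net with a projective edge crossing $\gamma$. By Theorem~\ref{thm-cgpv}, the form $\sk(H)$ factors through the operator of index 2 associated with $\gamma$. After we apply this operator to $T'\cdot s$, the curve $\gamma'$ bounds a disk containing one coupon of the dual pair. The strand following $\gamma'$ is colored in $\bb$ and passes over all the legs of this coupon. By naturality of the half braiding, it can be pulled across the disk. The result is the image of $T\cdot s$ under the same operator.
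\end{proof}

By Lemmas~\ref{lem-slide} and~\ref{lem-V}(b), there is a unique linear map $\Phi_H\co\sk(\Sigma;Y)\to V(\Sigma;Y)$ such that
\begin{equation}\label{eq-Phi}
V(H,T)\,\Phi_H(s)=\sk(H)(T\cdot s)\qquad\text{for all $T$ and $s$.}
\end{equation}
Any two collars are isotopic, so $\Phi_H$ depends only on the morphism $H$. Raising the weight of $H$ by $1$ multiplies $\Phi_H$ by $\delta^{-1}$. Composing $T$ in \eqref{eq-Phi} with graphs in $\Sigma\times[0,1]$, we see that $\Phi_H$ commutes with all morphisms of $\Sk(\Sigma)$ between projective markings.

\begin{lem}\label{lem-iso}
The map $\Phi_H$ is bijective for every projective marking. For two handlebodies $H$ and $H'$ for $\Sigma$, we have $\Phi_{H'}=a\,\Phi_H$ with a scalar $a\neq0$ independent of the marking.
\end{lem}

\begin{proof}
A Heegaard splitting of $S^3$ gives a cobordism $N\co S^2\to\Sigma$ with $H\circ N=D^3$. Hence $\sk(H)\neq0$. By Lemma~\ref{lem-descent}, there is $s\in\sk(\Sigma;P)$ with $\sk(H)(\ve\cdot s)\neq0$. Then $\Phi_H(s)\neq0$ by \eqref{eq-Phi}. By Lemma~\ref{lem-V}(a), any vector of $V(\Sigma;Y)$ with $Y$ projective is the image of $\Phi_H(s)$ under a morphism of $\Sk(\Sigma)$. So $\Phi_H$ is surjective for all projective $Y$.

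To prove injectivity, we may assume that $Y$ is a single positive point with projective color. The counit $\Ind(U(Y))\to Y$ is an epimorphism because $U$ is faithful, and so it splits. Thus $Y$ is a retract of $\Ind(X)$ for $X=U(Y)\oplus U(Y)^*$. By Lemma~\ref{lem-key}, the surjection $\Phi_H$ is bijective for the color $\Ind(X)$. By naturality, it is bijective for the retract $Y$.

Finally, the family $\Phi_{H'}\Phi_H^{-1}$ commutes with all linear maps between the spaces $V(\Sigma;Y)$, by Lemma~\ref{lem-V}(a). It is therefore multiplication by a single scalar.
\end{proof}

For a disjoint union $H$ of handlebodies, let $\Phi_H$ be the tensor product of the maps of the components. Formula \eqref{eq-Phi} continues to hold.

\subsection{Attaching a handle}
Let $M\co\Sigma\to\Sigma'$ be an elementary cobordism of index 1 or 2 with $\Sigma$ connected. Let $H'$ be a disjoint union of handlebodies for the components of $\Sigma'$. In index 1, assume that $H'$ contains a properly embedded disk $D$ whose boundary meets the belt circle $\beta$ transversely in one point. In both cases $H=H'\circ M$ is a handlebody for $\Sigma$. We give it the weight of the composition.

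\begin{lem}\label{lem-commute}
We have $\Phi_{H'}\,\sk(M)=V(M)\,\Phi_H$ for every projective marking $Y$ of $\Sigma^0$.
\end{lem}

\begin{proof}
We claim that every ribbon graph $T\subset H'$ ending at $Y$ can be isotoped into the part $\Sigma^0\times[0,1]$ of the collar. First push $T$ into the collar $\Sigma'\times[0,1]$. In index 2, the complement of $\Sigma^0$ in $\Sigma'$ consists of two disks, and the claim follows from general position. In index 1, the graph $T$ meets the annulus $\beta\times[0,1]$ in finitely many points. Move one of these points inside the annulus, avoiding the others, until it reaches the inner boundary next to $D$. Then slide the strand over $D$. Since $\partial D$ meets $\beta$ once, this removes the point and creates no new ones. Repeating this proves the claim.

Such a graph $T$ can also be regarded as lying in the collar of $\Sigma$ in $H$. By \eqref{eq-Phi}, Lemma~\ref{lem-handles} and Theorem~\ref{thm-cgpv}, for all $s\in\sk(\Sigma;Y)$,
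\begin{align*}
V(H',T)\,\Phi_{H'}\sk(M)(s)
&=\sk(H')\bigl(T\cdot\sk(M)(s)\bigr)=\sk(H')\,\sk(M)(T\cdot s)\\
&=\sk(H)(T\cdot s)=V(H,T)\,\Phi_H(s)\\
&=V(H',T)\,V(M)\,\Phi_H(s).
\end{align*}
The forms $V(H',T)$ span $V(\Sigma';Y)^*$ by Lemma~\ref{lem-V}(b), and the lemma follows.
\end{proof}

\subsection{The anomaly}\label{sec-anomaly}

\begin{lem}\label{lem-anomaly}
The category $\bb$ is anomaly free.
\end{lem}

\begin{proof}
Let $\Sigma$ be a torus. Choose simple closed curves $m_1,m_2,m_3$ on $\Sigma$, any two of which meet transversely in one point. Let $\lambda_i\subset H_1(\Sigma;\mathbb R)$ be the line spanned by $m_i$, and give $\Sigma$ the Lagrangian $\lambda_1$. Let $H_i$ be the solid torus for $\Sigma$ with meridian $m_i$. Let $M_j$ be the elementary cobordism of index 1 from a sphere to $\Sigma$ with belt circle $m_j$. Give all of them weight $0$, and mark one point off the three curves with the color $P$.

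For $i\neq j$, the composition $H_i\circ M_j$ is a ball of weight $w_{ij}=-\mu(\lambda_j,\lambda_1,\lambda_i)$. The Maslov index is antisymmetric, and it equals $\pm1$ on three distinct lines in a plane. So $w_{ij}=0$ if $i=1$ or $j=1$, and $w_{23}=-w_{32}=\pm1$. Lemma~\ref{lem-commute} gives
$$\delta^{w_{ij}}\,\Phi_{H_i}\,\sk(M_j)=V(M_j)\,\Phi_{D^3},$$
where $D^3$ has weight $0$. The right-hand side does not depend on $i$. It is non-zero, because $V(S^2;P)\neq0$ and the forms $V(H_i,T)V(M_j)$ span the dual of this space.

By Lemma~\ref{lem-iso}, we can write $\Phi_{H_i}=a_i\Phi_{H_1}$ with $a_i\neq0$. For fixed $j$, the scalar $a_i\delta^{w_{ij}}$ is then the same for both values $i\neq j$. Taking $j=1,2,3$, we get
$$a_2=a_3,\qquad a_1=a_3\,\delta^{w_{32}},\qquad a_1=a_2\,\delta^{w_{23}}.$$
Hence $\Delta_+/\Delta_-=\delta^2=1$.
\end{proof}

From now on $\DD=\Delta_\pm$, and we forget weights and Lagrangians.

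\subsection{Independence of the handlebody}

\begin{lem}\label{lem-indep}
The maps $\Phi_H$ do not depend on $H$, and they commute with diffeomorphisms of marked surfaces.
\end{lem}

\begin{proof}
We may assume that $\Sigma$ is connected. For a diffeomorphism $f\co\Sigma\to\Sigma'$, let $fH$ be the handlebody for $\Sigma'$ obtained from $H$ by changing the boundary parametrization by $f$. Formula \eqref{eq-Phi} gives
\begin{equation}\label{eq-equiv}
\Phi_{fH}=V(f)\,\Phi_H\,\sk(f)^{-1}.
\end{equation}
By Lemma~\ref{lem-iso}, all the families $\Phi_H$ lie on one line. By \eqref{eq-equiv}, the diffeomorphism group of $\Sigma$ acts linearly on this line. If $f$ extends over some handlebody $H$, then $fH=H$ as a morphism. Then $f$ fixes the non-zero vector $\Phi_H$, and so it acts trivially on the line.

This applies to every diffeomorphism isotopic to the identity. It also applies to the Dehn twist along any non-separating curve, since such a curve bounds a disk in some handlebody. These diffeomorphisms generate the group, by the Dehn--Lickorish theorem \cite{FM}. So the action is trivial. Every handlebody for $\Sigma$ has the form $fH$, which proves the first claim. The second claim now follows from \eqref{eq-equiv}.
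\end{proof}

We write $\Phi$ for $\Phi_H$.

\subsection{Proof of Theorems~\ref{thm-main} and~\ref{thm-graphs}}
\emph{Step 1: handles of index 1 and 2.} We show that $\Phi\,\sk(M)=V(M)\,\Phi$ for every elementary cobordism $M$ of index 1 or 2 and every projective marking $Y$ of $\Sigma^0$. By monoidality we may assume that $M$ is connected.

Suppose first that $\Sigma$ is connected. In index 2 the claim follows from Lemmas~\ref{lem-commute} and~\ref{lem-indep}. In index 1 the belt circle is non-separating, so a handlebody $H'$ as in Lemma~\ref{lem-commute} exists, and the same lemmas apply.

The remaining case is a 1-handle joining two components $\Sigma_1$ and $\Sigma_2$. Form the connected sum $\widetilde\Sigma$ of $\Sigma_1$ and $\Sigma_2$ along disks disjoint from $Y$ and from the feet of the handle. Let $N\co\widetilde\Sigma\to\Sigma_1\sqcup\Sigma_2$ be the elementary cobordism of index 2 which undoes this sum. Attaching the two handles in the other order, we get
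$$M\circ N=N'\circ M',$$
where $M'$ has index 1, $N'$ has index 2, and both have connected source. By Lemma~\ref{lem-handles}, $\sk(M)\sk(N)=\sk(N')\sk(M')$. The cases already treated now give
\begin{align*}
\Phi\,\sk(M)\,\sk(N)&=V(N')\,V(M')\,\Phi\\
&=V(M)\,V(N)\,\Phi=V(M)\,\Phi\,\sk(N).
\end{align*}
It suffices to check that $\sk(N)=\Phi^{-1}V(N)\Phi$ is surjective. Choose a connected cobordism $N_0\co\emptyset\to\widetilde\Sigma$. By (V3), the space $V(\Sigma_1\sqcup\Sigma_2;Y)$ is spanned by graphs in $N\circ N_0$. Any such graph can be moved off the cocore of the 2-handle, and hence into $N_0$ apart from the vertical strands over $Y$. It is admissible there because $Y$ is projective. So $V(N)$ is surjective, as required.

\emph{Step 2: arbitrary markings.} Let $\Sigma$ be connected and let $Y$ be any marking, possibly empty. The markings $(Y,P)$ and $(Y,P\otimes P)$ are projective. By Lemmas~\ref{lem-descent} and~\ref{lem-V}(c), the maps $\Phi$ for these two markings induce an isomorphism
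$$\Phi\co\sk(\Sigma;Y)\to V(\Sigma;Y),$$
characterized by $\Phi\ve=\ve\Phi$. If $Y$ is projective, this is the previous map, by naturality. It does not depend on the auxiliary point, since the maps defined by two such points are both induced from the marking containing both. For disconnected surfaces we take tensor products.

The extended $\Phi$ commutes with diffeomorphisms, with graphs in cylinders, and with handle operators of index 1 and 2. Indeed, add auxiliary $P$-colored points, one in each component of $\Sigma$ or of $\Sigma^0$, away from the graph or the handle. The identity in question holds for the enlarged marking. In both theories, the maps $\ve$ at the auxiliary points are surjective and commute with the operator. So the identity holds for $Y$.

For index 3, apply \eqref{eq-Phi} with $H=D^3$ and $T$ the coupon $\ve$. For $s\in\sk(S^2;P)$ we get
$$V(D^3)\,\Phi(\ve\cdot s)=V(D^3,\ve)\,\Phi(s)=\sk(D^3)(\ve\cdot s).$$
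Hence $V(D^3)\Phi=\sk(D^3)$ on $\sk(S^2)$.

\emph{Step 3: conclusion.} For any decomposition of a morphism $(M,T)$ of $\Cob^\nc_\bb$, the composition of the operators of the pieces equals $\Phi^{-1}V(M,T)\Phi$ by Step 2. This proves Theorem~\ref{thm-graphs}(a) and the existence in (b).

Any monoidal natural isomorphism satisfies \eqref{eq-Phi}, because $(H,T)$ is a morphism of $\Cob^\nc_\bb$ to the empty surface. It therefore equals $\Phi$ on projective markings, and then on all markings by Lemma~\ref{lem-descent}. This proves the uniqueness in (b).

For (c), set $v_Q=\Phi^{-1}V(b_Q)$. It satisfies the stated formula by (V2). It is the only such vector, because the forms $V(D^3,T_f)$ span the dual space by Lemma~\ref{lem-V}(b). Every morphism of $\Cob^\ad_\bb$ is a composition of balls $b_Q$, tensored with identities, and a morphism of $\Cob^\nc_\bb$. So $\Phi^{-1}V\Phi$ is the asserted extension.

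On $\Cob^\nc$, the functor of (a) is the functor of Theorem~\ref{thm-cgpv}. Together with Lemma~\ref{lem-anomaly}, this gives Theorem~\ref{thm-main}. \qed

\section{The coend of the center and proof of Lemma~\ref*{lem-key}}\label{sec-coend}

\subsection{Induced objects}
We recall from \cite{DS,BV} that
$$U\Ind(X)=\int^{A\in\cc}A^*\otimes X\otimes A .$$
Let $i_A\co A^*\otimes X\otimes A\to U\Ind(X)$ be the universal morphisms. The morphism $i_G$ is an epimorphism, and $u=i_\un$ is the unit of the adjunction. The half braiding $\sigma$ of $\Ind(X)$ satisfies
\begin{equation}\label{eq-ind}
i_A=(\lev_A\otimes\id)(\id_{A^*}\otimes\sigma_A)(\id_{A^*}\otimes u\otimes\id_A).
\end{equation}
Thus the diagram of $i_A$ consists of the coupon $u$, followed by an $\Ind(X)$-colored strand passing over an $A$-colored cap.

\subsection{The coend of the center}
Set
$$K=\int^{A,B\in\cc}A^*\otimes B^*\otimes A\otimes B .$$
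The following is the unimodular case of the description of $\LL$ in \cite{BV}.

\begin{lem}\label{lem-K}
$U(\LL)\simeq K$.
\end{lem}

\begin{proof}
Since $U$ commutes with duality, the functor $B\mapsto\Ind(B^*)^*$ is right adjoint to $U$. It is therefore isomorphic to $\Ind$, and so $\Ind(B)^*\simeq\Ind(B^*)$ naturally in $B$. We obtain
\begin{align*}
U(\LL)&\simeq\int^{Z\in\bb}U(Z)^*\otimes U(Z)\simeq\int^{B\in\cc}U\Ind(B)^*\otimes B\\
&\simeq\int^{B\in\cc}U\Ind(B^*)\otimes B\simeq K .
\end{align*}
The first isomorphism uses the exactness of $U$. The second is the change of variable in a coend along the adjunction between $\Ind$ and $U$; it is induced by the counit, and its inverse by the unit. The last is the Fubini theorem for coends.
\end{proof}

\subsection{Proof of Lemma~\ref{lem-key}}
Let $g$ be the genus of $\Sigma$, and let $p$ be the marked point. Consider a net on this marked surface. The edge ending at $p$ has the projective color $U\Ind(X)$, so the epimorphism $i_G$ has a section $j$. Insert $\id=i_Gj$ on this edge and expand $i_G$ by \eqref{eq-ind}. Then use (N3) to push the $G$-colored cap off the edge, across $p$. In a small disk around $p$, the net now consists of an $X$-colored edge, the coupon $u$, and the end at $p$.

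The complement of this disk is a disk with $2g$ bands. We attach the bands in the standard pattern and let the $X$-colored edge arrive at the central disk before the first band. By isotopy and (N2), the net can be reduced to a single coupon in the central disk and a single strand in each band. These moves are allowed because the $X$-colored edge is projective. As $X\simeq X^*$, the color of the coupon can be read as an element of
$$\Hom_\cc\Bigl(X,\ \bigotimes_{r=1}^gA_r^*\otimes B_r^*\otimes A_r\otimes B_r\Bigr),$$
where $A_r$ and $B_r$ are the colors of the strands in the bands. Moving a morphism along a band gives the dinaturality relation in the corresponding variable. By \eqref{eq-coend}, the space $\sk(\Sigma;\Ind(X))$ is therefore a quotient of $\Hom_\cc(X,K^{\otimes g})$.

By Lemma~\ref{lem-K} and adjunction,
$$\Hom_\cc(X,K^{\otimes g})\simeq\Hom_\cc\bigl(X,U(\LL^{\otimes g})\bigr)\simeq\Hom_\bb(\Ind(X),\LL^{\otimes g}).$$
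By \eqref{eq-dimV}, the last space has the same dimension as $V(\Sigma;\Ind(X))$. \qed

\end{document}
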